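\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\title{Hamiltonian loops on minimal symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct non-contractible loops of Hamiltonian diffeomorphisms on minimal symplectic $4$-manifolds which are neither rational nor ruled, and detect them by Seiberg--Witten theory in families. For the product of a torus and a genus two surface of the same area, we prove that the fundamental group of the Hamiltonian group has infinite rank. For a K\"ahler form on the simply-connected elliptic surface $E(3)$, we prove that it is not finitely generated. All our loops are contractible through diffeomorphisms. We also obtain analogues of both results in every odd degree.
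\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic $4$-manifold. Write $\mathcal{S}_0(X,\omega)$ for the space of symplectic forms isotopic to $\omega$, and $\Symp_0(X,\omega)$ for the group of symplectomorphisms which are smoothly isotopic to the identity. Moser's fibration $\Symp_0\to\Diff_0\to\mathcal{S}_0$ compares the symplectic and smooth symmetries of $X$ through the exact sequence
\begin{equation}\label{LES}
\pi_2\Diff_0\to\pi_2\mathcal{S}_0\to\pi_1\Symp_0\to\pi_1\Diff_0\to\pi_1\mathcal{S}_0\to\pi_0\Symp_0\to 1 .
\end{equation}
Building on Kronheimer's invariant of families of symplectic forms \cite{Kr}, work of Smirnov \cite{Sm}, J.~Lin \cite{Lin} and Mu\~noz-Ech\'aniz \cite{ME} shows that the last three groups can all be infinitely generated, already for $K3$ surfaces. This article is about the preceding term, $\pi_1\Symp_0$, and its subgroup $\pi_1\Ham(X,\omega)$ of \textit{Hamiltonian loops}.

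In dimension four there are two known sources of such loops (see \cite{Mc2} for a survey). Rational and ruled surfaces carry many \cite{Gr85,AM}, and a blow-up carries loops obtained by moving the centre of the blow-up \cite{Ke,Mc1}. Neither source is available on a minimal manifold which is not rational or ruled. In particular, such a manifold has no Hamiltonian circle action \cite{Ka}. To our knowledge, both of the following questions were open.

\begin{question}\label{Q1}
Can a minimal symplectic $4$-manifold which is neither rational nor ruled carry a non-contractible Hamiltonian loop?
\end{question}

\begin{question}\label{Q2}
Is $\pi_1\Ham(X,\omega)$ finitely generated for every closed simply-connected symplectic $4$-manifold?
\end{question}

Concerning the second, it is known that the rank can be arbitrarily large \cite{Pe}. We answer Question \ref{Q1} affirmatively and Question \ref{Q2} negatively. The classes we find are invisible to smooth topology: they lie in the groups
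\[
\mathcal{H}_m(X,\omega):=\ker\big(\pi_m\Ham(X,\omega)\to\pi_m\Diff(X)\big),\qquad m\geq1 .
\]
A loop of symplectomorphisms which is smoothly contractible has zero flux. Hence Moser's fibration identifies
\begin{equation}\label{coker}
\mathcal{H}_m(X,\omega)=\mathrm{coker}\big(\pi_{m+1}\Diff_0(X)\to\pi_{m+1}\mathcal{S}_0(X,\omega)\big).
\end{equation}

\subsection{Products of surfaces}
Let $\Sigma_g$ denote the closed oriented surface of genus $g$.

\begin{thm}\label{thm:product}
Let $g\geq2$, and let $\omega$ be a product symplectic form on $X=\Sigma_g\times T^2$ for which $\mathrm{area}(\Sigma_g)/\mathrm{area}(T^2)$ is a positive integer. Then $\mathcal{H}_{2g-3}(X,\omega)$ contains a free abelian group of infinite rank. In particular, $\pi_1\Ham(\Sigma_2\times T^2,\omega)$ has infinite rank.
\end{thm}

This is in contrast with the two factors, whose Hamiltonian groups are contractible.

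\subsection{Simply-connected surfaces}
Let $E(n)$ denote the simply-connected minimal elliptic surface with Euler characteristic $12n$ and no multiple fibers.

\begin{thm}\label{thm:elliptic}
For each $n\geq3$ there is a K\"ahler form $\omega$ on $E(n)$, with integral cohomology class, such that $\mathcal{H}_{2n-5}(E(n),\omega)$ surjects onto an infinite-dimensional vector space over $\Z/2$. In particular, $\pi_1\Ham(E(3),\omega)$ is not finitely generated.
\end{thm}

The forms in Theorem \ref{thm:elliptic} are explicit. They come from those of Theorem \ref{thm:product} by the Kummer construction, with $n=g+1$. The proof also carries the infinite-generation results of \cite{Sm,ME} from $K3$ surfaces over to the next elliptic surface:

\begin{corollary}\label{cor:mcg}
For the same form on $E(3)$, the group $(\pi_0\Symp_0(E(3),\omega))^{\mathrm{ab}}$ has infinite rank.
\end{corollary}

\subsection{Earlier work}
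Kronheimer \cite{Kr} detected odd-dimensional spheres in $\mathcal{S}_0$ by counting Seiberg--Witten solutions in a class of non-positive area. For rational ruled surfaces, Abreu--McDuff \cite{AM} showed that his spheres give non-trivial classes in the symplectomorphism group. The idea of proving such statements by comparing with the charge-conjugate equations is due to Smirnov \cite{Sm}. It was developed in \cite{ME} and by Du \cite{Du1,Du2}. In particular, \cite{Du1} finds infinitely generated homotopy groups in even degrees for blow-ups of tori and $K3$ surfaces.

These spheres arise by shrinking a curve of negative self-intersection: a $(-2)$-sphere in \cite{Sm,ME}, or a $(-1)$-torus in the elliptic twists of Shevchishin--Smirnov \cite{SS}. Such a curve is rigid, and contributes to the homotopy of $\Symp_0$ in even degree. We shrink instead a curve of self-intersection \textit{zero}. The resulting families come with an extra circle parameter, which is what produces classes of odd degree. The moduli spaces which detect them are circles rather than points. On $\Sigma_g\times T^2$ we record their class in the Jacobian torus. On $E(n)$ we record their spin structure, an idea taken from the Bauer--Furuta invariant \cite{BF} as used in \cite{KM}.

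\subsection{Outline and comments}
\S\ref{sec:forms} constructs the families. We attach to a symplectic immersion of the universal cover of $T^2$ in $H^1(\Sigma_g,\R)$, with periodic derivative, a symplectic form on $\Sigma_g\times T^2$ for which $\Sigma_g$ has area zero. Such immersions are flexible \cite{Gr86}, and we write down the families we need by hand.

\S\ref{sec:invariant} defines the invariants. The conjugate equations have no solutions because the canonical class pairs non-negatively with every pseudo-holomorphic curve. This is the one place where minimality is used.

\S\ref{sec:calc} contains the main calculation. Our families are not K\"ahler, but after a point constraint is imposed they can be deformed to K\"ahler families. No gluing theorem is needed.

\S\ref{sec:infinite} proves the results above. We do not determine any of these homotopy groups completely. The method needs a non-zero canonical class, so it leaves open whether a $K3$ surface carries a non-contractible Hamiltonian loop.

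\section{Families of forms with a surface of area zero}\label{sec:forms}

\subsection{Notation and conventions}\label{sub:notation}
Fix integers $g\geq2$ and $k\geq1$. Let $\Sigma$ be a hyperelliptic curve of genus $g$, with involution $\iota$. Let $\mu$ be an $\iota$-invariant area form of total area one, which near each Weierstrass point is Euclidean in a holomorphic coordinate linearising $\iota$. Let $T=\C/\Z[i]$, with coordinate $z=x+iy$ and area form $\tau=dx\wedge dy$. Set $Y=\Sigma\times T$. We treat two cases together.
\begin{itemize}
\item In the \textit{product case}, $G$ is the trivial group and $X=Y$.
\item In the \textit{Kummer case}, $G=\{\pm1\}$ acts on $Y$ by $(\iota,-1)$, and $X$ is the minimal resolution of $Y/G$. The elliptic fibration $X\to\Sigma/\iota$ has a section and $2g+2$ singular fibers of type $I_0^*$, so $X=E(g+1)$.
\end{itemize}
Forms on $Y$ are always $G$-invariant, and we identify surfaces in $X$ with their Poincar\'e duals. In both cases $b^+(X)=2g+1$, the canonical class $K$ is a positive multiple of the elliptic fiber $F$, and $X$ contains no smoothly embedded $(-1)$-sphere \cite{FM97}. Let $e$ be the class of the image of $\Sigma\times\{p\}$, for generic $p\in T$. Then
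\[
K^2=0,\qquad e^2=0,\qquad K\cdot e=2g-2 .
\]

A \textit{fibered form} is a closed $2$-form on $Y$ of the shape
\[
\omega=\tau+\alpha_1\wedge dx+\alpha_2\wedge dy+\beta ,
\]
where $\alpha_1,\alpha_2$ are $1$-forms and $\beta$ is a $2$-form on $\Sigma$, all depending on $z$. In the Kummer case we require that $\alpha_1=\alpha_2=0$ and $\beta$ is a constant multiple of $\mu$ near each fixed point. We have
\begin{equation}\label{zeta}
\omega=\tfrac i2\,\zeta\wedge\bar\zeta+(\beta-\alpha_1\wedge\alpha_2),\qquad \zeta:=dz-i(\alpha_1+i\alpha_2).
\end{equation}
Let $J$ be the almost-complex structure whose $(1,0)$-forms are spanned by $\zeta$ and those of $\Sigma$. By (\ref{zeta}), if $\omega^2>0$ then $(\omega,J)$ is almost-K\"ahler. Adding $t\mu$ to $\omega$, with $t\geq0$, does not change $J$. It preserves the condition $\omega^2>0$, and achieves it for large $t$.

In the Kummer case $J$ is the product complex structure near the fixed points, so it induces an almost-complex structure on $X$. If $\omega^2>0$ then $(\omega,J)$ is flat there. We replace it by a standard $U(2)$-invariant K\"ahler form on the resolution, giving each exceptional curve a small area $\rho$. This can be done smoothly in compact families. It preserves the area of $e$, and cohomologous forms remain cohomologous. Only finitely many compact families will occur. We take one rational $\rho$ small enough for all of them, and keep the same notation on $X$.

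\subsection{From immersions to symplectic forms}
Let $V=H^1(\Sigma,\R)$, with the symplectic form $\Omega(v,v')=-\int_\Sigma v\wedge v'$. Minus the Hodge star is an $\Omega$-compatible complex structure $I$ on $V$.

We need a map $u=(u_1,u_2):\Sigma\to T$ of degree $-1$, with $u\circ\iota=-u$ and $u^*\tau\leq0$, which is constant near each Weierstrass point. To get one, identify an $\iota$-invariant one-holed torus in $\Sigma$, equivariantly and reversing orientation, with the complement of a small square about $0\in T$. Then apply in each coordinate an odd monotone circle map of degree one which is constant near $0$ and $\frac12$, so as to collapse a neighborhood of the square, and extend by a constant.

Put $\theta_j=du_j$ and $v_j=[\theta_j]$, so that $\Omega(v_1,v_2)=1$. Extend $v_j\mapsto\theta_j$ to a linear choice of closed representatives $v\mapsto\theta_v$ which are $\iota$-odd and vanish near the Weierstrass points. Choose also $\iota$-invariant $1$-forms $\gamma(v,v')$ on $\Sigma$, bilinear in $v$ and $v'$, such that
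\[
d\gamma(v,v')=\theta_v\wedge\theta_{v'}+\Omega(v,v')\,\mu .
\]
Let $D\subset T$ be the closed disk of radius $\frac18$ about $\frac14(1+i)$.

\begin{definition}
A closed $V$-valued $1$-form $\psi=\psi_x\,dx+\psi_y\,dy$ on $T$ is \textit{admissible} if the functions $\psi_x,\psi_y$ are $G$-invariant, and constant outside a compact subset of the interior of $G\cdot D$. We set
\[
P_\psi=\Omega(\psi_x,\psi_y):T\to\R,\qquad \nu_\psi=\psi_x-I\psi_y:T\to V .
\]
We call $\psi$ \textit{positive} if $P_\psi>0$ everywhere and $\psi$ agrees with $\psi^0:=v_1\,dx+v_2\,dy$ outside $G\cdot D$.
\end{definition}

At a zero of $\nu_\psi$ we have $P_\psi=\Omega(I\psi_y,\psi_y)\leq0$. So $\nu_\psi$ is nowhere zero if $\psi$ is positive.

For admissible $\psi$ and $0<\eps<1$, define a fibered form by
\[
\omega_\psi=\tau+\eps\,\Xi_\psi+\eps^2\,d\big(\gamma(\psi_x,\psi_y)\big),\qquad \Xi_\psi=\theta_{\psi_x}\wedge dx+\theta_{\psi_y}\wedge dy .
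\]
Choose non-negative even functions $f_1,f_2$ on $\R/\Z$ which vanish on $\pm[\frac18,\frac38]$ and have integrals $k-\eps$ and $1-\eps$. Put
\[
\widetilde\omega_\psi=\omega_\psi+f_1(x)\,\theta_1\wedge dx+f_2(y)\,\theta_2\wedge dy .
\]
Finally, let $\Theta$ be the diffeomorphism $(q,x,y)\mapsto(q,\,x+u_2(q),\,y-ku_1(q))$ of $Y$. From now on
\[
\omega:=\Theta^*(\tau+k\mu).
\]
In the Kummer case $\Theta$ is $G$-equivariant and is a translation near each fixed point, so it lifts to $X$. Thus $(X,\omega)$ is symplectomorphic to a product in the product case, and to a K\"ahler surface with rational K\"ahler class in the Kummer case. Up to scale, these are the manifolds of Theorems \ref{thm:product} and \ref{thm:elliptic}.

\begin{lemma}\label{lem:forms}
Let $\psi$ range over a compact family of positive forms. For all small $\eps$:
\begin{enumerate}
\item the forms $(1-t)\omega_\psi+t\widetilde\omega_\psi$, $0\leq t\leq1$, are symplectic and give $e$ area zero;
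\item the forms $\widetilde\omega_\psi$ are cohomologous to $\omega$;
\item $\widetilde\omega_{\psi^0}$ is joined to $\omega$ through cohomologous symplectic fibered forms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The restrictions to $\Sigma\times\{p\}$ are exact. Over $G\cdot D$ the $f_j$ vanish. Since $\frac12\Xi_\psi^2=-\theta_{\psi_x}\wedge\theta_{\psi_y}\wedge\tau$, the definition of $\gamma$ gives
\[
\tfrac12\,\omega_\psi^2=\eps^2P_\psi\;\mu\wedge\tau+O(\eps^3)>0 .
\]
Elsewhere $\psi=\psi^0$, and half the square of the form in question is exactly
\begin{equation}\label{outside}
\Big(\eps^2\mu+\big((\eps+tf_1)(\eps+tf_2)-\eps^2\big)(-\theta_1\wedge\theta_2)\Big)\wedge\tau>0 .
\end{equation}

(2), (3) The difference $\psi-\psi^0$ is closed and supported in disks, hence exact. So the class of $\widetilde\omega_\psi$ does not depend on $\psi$. For $\psi=\psi^0$, formula (\ref{outside}) holds on all of $Y$ and for any non-negative $f_j$. We may therefore deform $f_1,f_2$ linearly to their mean values. The resulting form is
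\[
(dx+\theta_2)\wedge(dy-k\theta_1)+\beta',\qquad \beta'=\eps^2\mu+(k-\eps^2)(-\theta_1\wedge\theta_2).
\]
Here $\beta'$ is an area form of total area $k$. Deforming it linearly to $k\mu$ gives $\omega$.
\end{proof}

\subsection{A family of immersions}
Identify $(V,\Omega)$ symplectically with $\C^g$, so that $v_1=(1,0,\dots,0)$ and $v_2=(i,0,\dots,0)$. In this subsection the coordinate $z$ is centred at the centre of $D$. Choose a radial cut-off function $\chi$ on $D$, equal to $1$ near $0$ and to $0$ near $\partial D$. Choose $h(z)=R(|z|)z/|z|$, where $R(r)=r^3$ near $0$, $R(r)=r$ near $\partial D$, and $R'(r)>0$ for $r>0$. For $c\in\C$ and $s\in\C^{g-1}$ set
\[
\Psi_{c,s}(z)=\big(h+s_1\chi z,\ \ c\chi z^2,\ \ s_2\chi z,\ \dots,\ s_{g-1}\chi z\big).
\]
Let $\psi_{c,s}$ be the admissible form which equals $d\Psi_{c,s}$ on $D$ and $\psi^0$ outside $G\cdot D$. On $D$, the function $P_{\psi_{c,s}}$ is the sum of the Jacobians of the $g$ components of $\Psi_{c,s}$.

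\begin{lemma}\label{lem:family}
There are $\delta,s_0>0$ with the following properties. Let
\[
W=\{|c|=\delta\}\times\{|s|\leq s_0\},\qquad s^*=(s_0,0,\dots,0).
\]
\begin{enumerate}
\item The form $\psi_{c,s}$ is positive for $(c,s)\in\partial W$.
\item The form $\psi_{c,s^*}$ is positive for all $|c|\leq\delta$, and $\psi_{0,s^*}$ is joined to $\psi^0$ through positive forms.
\item The map $\nu:W\times D\to V$, $(c,s,z)\mapsto\nu_{\psi_{c,s}}(z)$, vanishes exactly on the circle $\{s=0,\ z=0\}$. Up to a fixed linear isomorphism, its derivative normal to this circle is
\begin{equation}\label{framing}
(s,z)\mapsto(s_1,\,2cz,\,s_2,\dots,s_{g-1}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\chi=1$ and $h=z|z|^2$ on $|z|\leq r_0$. There we have
\[
P=\big|2|z|^2+s_1\big|^2-|z|^4+4|c|^2|z|^2+\sum_{j\geq2}|s_j|^2 .
\]
Choose $\delta\leq r_0$ so small that $P>0$ on $|z|\geq r_0$ when $|c|=\delta$ and $s=0$. For these parameters $P>0$ whenever $z\neq0$. Hence $P>0$ on $|z|\geq\delta$ for all $(c,s)\in W$, if $s_0$ is small. On $|z|\leq\delta$,
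\[
P\geq\big|2|z|^2+s_1\big|^2+3\delta^2|z|^2+\sum_{j\geq2}|s_j|^2 .
\]
So on $W\times D$ the function $P$ is positive except where $s=0$ and $z=0$. This proves (1).

For (2), $\Psi_{0,s^*}$ is a radial map with profile $R(r)+s_0r\chi$. This profile has positive derivative if $s_0$ is small, and so does its linear interpolation with $r$. Thus $\psi_{0,s^*}$ is joined to $\psi^0$ through positive forms. For $s=s^*$ the function $P$ is affine in $|c|^2$, and positive for $c=0$ and for $|c|=\delta$. It is therefore positive in between.

For (3), $\nu$ can vanish only where $P\leq0$. To first order in $(s,z)$ we have $\psi_x=L$ and $\psi_y=iL$, where $L$ is the map (\ref{framing}). So $\nu=(1-I\circ i)L$ to first order. The operator $1-I\circ i$ is invertible, because $v=Iiv$ implies $\Omega(v,iv)=\Omega(Iiv,iv)\leq0$.
\end{proof}

\subsection{The spheres of symplectic forms}
Write $\widetilde\omega_{c,s}$ for $\widetilde\omega_{\psi_{c,s}}$, and take $\eps$ small. By Lemmas \ref{lem:forms} and \ref{lem:family}, these forms lie in $\mathcal{S}_0=\mathcal{S}_0(X,\omega)$ when $(c,s)\in\partial W$. We define
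\[
\mathbf{y}:S^{2g-3}\to\mathcal{S}_0,\quad s\mapsto\widetilde\omega_{\delta,s},
\]
and a family $\xi:S^1\times S^{2g-3}\to\mathcal{S}_0$ by
\[
\xi(t,s)=R_t^*\,\widetilde\omega_{\delta,s}\quad\text{(product case)},\qquad \xi(c,s)=\widetilde\omega_{c,s}\quad\text{(Kummer case)}.
\]
Here $R_t$, for $t\in\R/\Z$, is the translation $y\mapsto y+t$. We give $S^1\times B^{2g-2}$ the spin structure for which the circle factor bounds, and restrict it to the boundary.

\begin{proposition}\label{prop:sphere}
\begin{enumerate}
\item The family $\xi$ is spin bordant in $\mathcal{S}_0$ to a sphere, which defines a class $\mathbf{x}\in\pi_{2g-2}\mathcal{S}_0$.
\item The families $\mathbf{y}$ and $\xi$ extend over $B^{2g-2}$ and $S^1\times B^{2g-2}$, respectively, to families of symplectic forms with cohomology classes in $[\omega]+\R_{\geq0}F$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The loop $\xi|_{S^1\times\{s^*\}}$ is contractible in $\mathcal{S}_0$. In the Kummer case this is Lemma \ref{lem:family}(2). In the product case, apply $R_t^*$ to a path from $\widetilde\omega_{\delta,s^*}$ to the $R_t$-invariant form $\omega$. Surgery on this circle with the product framing gives $S^{2g-2}$. The spin structure and the map to $\mathcal{S}_0$ both extend over the trace of the surgery.

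(2) The same formulas define cohomologous fibered forms for all $|s|\leq s_0$, and these are symplectic near the boundary. Add a non-negative multiple of $\mu$ which is zero on the boundary and large away from a collar.
\end{proof}

\section{A refinement of Kronheimer's invariant}\label{sec:invariant}

\subsection{Two vanishing results}
Let $\mathcal{AK}$ be the space of almost-K\"ahler structures on $X$ whose symplectic form is deformation equivalent to $\omega$. Let $\mathscr{P}$ be the contractible space of perturbations of the Seiberg--Witten equations, that is, of pairs consisting of a metric and an imaginary self-dual $2$-form.

A point of $\mathcal{AK}$ and a number $r>0$ determine Taubes' perturbation $\eta_r^+\in\mathscr{P}$ (see \cite{T96} or \cite[\S3.1]{ME}). We write $\eta_r^-$ for the perturbation with the same metric and the opposite $2$-form. Given $a\in H^2(X,\Z)$, a point of $\mathcal{AK}$ splits the positive spinor bundle of $\mathfrak{s}_\omega+a$ as $E\oplus(E\otimes K^{-1})$, where $c_1(E)=a$. We write a spinor accordingly as $(\Phi_1,\Phi_2)$. A \textit{$J$-subvariety} is a finite sum of irreducible closed $J$-holomorphic curves with positive multiplicities.

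\begin{theorem}[Taubes, {\cite[Theorem 1.3]{T96}}]\label{thm:taubes}
Let $(\omega_i,J_i)$ converge smoothly to $(\omega_\infty,J_\infty)$ in $\mathcal{AK}$, and let $r_i\to\infty$. Suppose that for each $i$ the equations in $\mathfrak{s}_\omega+a$ with perturbation $\eta^+_{r_i}(\omega_i,J_i)$ have a solution. Then, after passing to a subsequence, there is a $J_\infty$-subvariety in the class $a$ which contains every limit of zeros of the components $\Phi_1$.
\end{theorem}

The statement in \cite{T96} is for a constant sequence $(\omega_i,J_i)$. We use the standard extension to convergent sequences. It has the same proof, since the constants in Taubes' estimates depend only on bounds for finitely many derivatives of the almost-K\"ahler structure. (Compare \cite[\S7]{HT}, where families are treated on cobordisms.)

For the rest of this section $a$ is a class with
\[
a^2=0,\qquad K\cdot a=2g-2 .
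\]
The moduli space in $\mathfrak{s}_\omega+a$ has expected dimension $a^2-K\cdot a=2-2g$. Let $\mathcal{N}_a\subset\mathcal{AK}$ consist of the structures with no $J$-subvariety in the class $a$. If $[\omega]\cdot a\leq0$, then a family in $\mathcal{S}_0$ lifts to a family in $\mathcal{N}_a$, uniquely up to homotopy.

\begin{lemma}\label{lem:vanishing}
For large $r$, the equations in $\mathfrak{s}_\omega+a$ have no solutions
\begin{enumerate}
\item for the perturbations $\eta_r^+$, over a given compact subset of $\mathcal{N}_a$;
\item for the perturbations $\eta_r^-$, over a given compact subset of $\mathcal{AK}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem \ref{thm:taubes}. For (2), charge conjugation turns such a solution into a solution in $\mathfrak{s}_\omega+K-a$ with perturbation $\eta_r^+$. So it is enough to show that no $J$ occurring in $\mathcal{AK}$ has a subvariety in the class $K-a$. As $K\cdot(K-a)=2-2g<0$, such a subvariety would have an irreducible component $C$ with $K\cdot C<0$.

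Since $b^+>1$, the class $K$ has non-zero Seiberg--Witten invariant \cite{T94}. It is therefore represented by a $J$-subvariety. By positivity of intersections, $C$ is one of its components and $C^2<0$. The adjunction inequality then makes $C$ an embedded $(-1)$-sphere, and $X$ contains none.
\end{proof}

\subsection{Structures on the moduli spaces}
Fix a homological orientation of $X$. Let $\mathscr{B}^*$ be the space of pairs consisting of a metric and a gauge-equivalence class of irreducible configurations in $\mathfrak{s}_\omega+a$. Let $\Ind$ be the oriented real index bundle over $\mathscr{B}^*$ of the linearised, gauge-fixed equations.

Let $Z$ be a compact oriented manifold with $\dim Z\leq2g$. Reducible solutions occur in codimension $b^+=2g+1$, so a generic map $\Gamma:Z\to\mathscr{P}$ avoids them. Its parametrised moduli space $M(\Gamma)$ is a compact oriented manifold of dimension $\dim Z+2-2g$, with stable tangent bundle $TZ\oplus\Ind$. When $M(\Gamma)$ is closed and one-dimensional we extract a number from it as follows.

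\subsubsection{The product case}
Fix a Weierstrass point $w\in\Sigma$ and let $\ell$ be the circle $\{w\}\times\{y=0\}$. The holonomy of the determinant connection around $\ell$ defines a map $\mathscr{B}^*\to U(1)$. We let $\langle M(\Gamma)\rangle\in\Z$ be its degree on $M(\Gamma)$.

\subsubsection{The Kummer case}
Here $b_1=0$, so $\mathscr{B}^*\simeq\C P^\infty$. After scaling away the terms of the linearisation which involve the spinor, $\Ind$ becomes the sum of a trivial virtual bundle and the index bundle of the Dirac operator. The constant gauge transformations act on the latter with weight one, and its complex rank is
\[
(g+1)+\tfrac12(a^2-K\cdot a)=2 .
\]
So it is the sum of two copies of a line bundle, and $w_2(\Ind)=0$. Since $\mathscr{B}^*$ is simply-connected, $\Ind$ has a unique spin structure. Thus $M(\Gamma)$ is spin whenever $Z$ is. We let $\langle M(\Gamma)\rangle\in\Omega_1^{\mathrm{spin}}=\Z/2$ be its bordism class. In this case all parameter spaces of one-dimensional moduli spaces, and all bordisms between them, are understood to be spin.

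\subsection{The invariants}

\begin{definition}
Let $B$ be a closed oriented manifold of dimension $2g-3$ or $2g-2$, and let $\phi:B\to\mathcal{N}_a$ be a smooth family. Take $r$ large. Choose a generic map $\Gamma:B\times[-1,1]\to\mathscr{P}$ which equals $\eta_r^\pm\circ\phi$ on $B\times\{\pm1\}$. By Lemma \ref{lem:vanishing}, $M(\Gamma)$ is closed. We set
\[
q_a(\phi)=\#M(\Gamma)\quad\text{if }\dim B=2g-3,\qquad q'_a(\phi)=\langle M(\Gamma)\rangle\quad\text{if }\dim B=2g-2 .
\]
\end{definition}

\begin{proposition}\label{prop:properties}
\begin{enumerate}
\item The numbers $q_a(\phi)$ and $q'_a(\phi)$ depend only on the bordism class of $\phi$ in $\mathcal{N}_a$.
\item Suppose $\phi$ extends to a map $Z\to\mathcal{AK}$, where $Z$ is compact and $\partial Z=B$. Let $M$ be the moduli space over $Z$ for a small generic perturbation of $\eta_r^+$, with $r$ large. Then $q_a(\phi)=\pm\#M$, respectively $q_a'(\phi)=\pm\langle M\rangle$.
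\item If $[\omega]\cdot a\leq0$, then $q_a$ and $q'_a$ induce homomorphisms on $\pi_{2g-3}\mathcal{S}_0$ and $\pi_{2g-2}\mathcal{S}_0$ which vanish on the images of the homotopy groups of $\Diff_0(X)$.
\item Let $\varphi$ be a symplectomorphism of $(X,\omega)$, fixing $\ell$ pointwise in the product case. Then $q_{\varphi^*a}(\varphi^*\phi)=\pm q_a(\phi)$, and likewise for $q'$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the situation of (2), extend the perturbations generically over $Z\times[-1,1]$, with ends given by $\eta_r^-$ and the small perturbation of $\eta_r^+$. This space has dimension at most $2g$, so there are no reducibles. There are no solutions over $Z\times\{-1\}$, by Lemma \ref{lem:vanishing}(2). We obtain a bordism between $M(\Gamma)$ and $M$, up to orientation. This proves (2).

If $Z$ maps to $\mathcal{N}_a$ then $M$ is empty. Also, increasing $r$ creates no solutions at the ends. This gives independence of the choices, and (1).

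For (3), additivity follows from (1). Consider a family $f_b^*(\omega,J)$, with $f_b\in\Diff_0(X)$. A generic path $\Gamma_0$ from $\eta_r^-(\omega,J)$ to $\eta_r^+(\omega,J)$ carries no solutions, because $3-2g<0$. Then neither does the family $\Gamma=f_b^*\Gamma_0$, so the invariant is zero.

For (4), pull back $\Gamma$ by $\varphi$. This identifies the moduli spaces up to a global change of orientation. It preserves the holonomy around $\ell$ in the product case, and the unique spin structure on $\Ind$ in the Kummer case.
\end{proof}

By (\ref{coker}), $q'_a$ therefore descends to $\mathcal{H}_{2g-3}(X,\omega)$ whenever $[\omega]\cdot a\leq0$.

\section{Calculations}\label{sec:calc}

For admissible $\psi$ and $\lambda\in[0,1]$, consider the fibered form
\[
\omega_\psi^\lambda=\tau+\mu+\eps\,\Xi_\psi+\lambda\eps^2\,d\big(\gamma(\psi_x,\psi_y)\big),
\]
and its almost-complex structure $J_\psi^\lambda$. For $\psi$ in a compact family and $\eps$ small, these are almost-K\"ahler structures. Note that $\omega_\psi^1=\omega_\psi+\mu$. We shall show that the moduli space in the class $e$ is bordant to the zero set of $\nu_\psi$.

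\subsection{Curves for small $\eps$}
Given a subvariety $C$ of $X$, let $\widehat C$ be the $G$-invariant subvariety of $Y$ obtained by discarding any exceptional components and pulling back.

\begin{lemma}\label{lem:curves}
Let $\eps_i\to0$ and $\lambda_i\in[0,1]$, and let $\psi_i\to\psi$ be a smoothly convergent sequence of admissible forms. Let $C_i$ be a $J^{\lambda_i}_{\psi_i}$-subvariety in the class $e$, where we take $\eps=\eps_i$. After passing to a subsequence, the supports of $\widehat C_i$ converge in the Hausdorff sense to $\Sigma\times\Lambda$, where $\Lambda\subset T$ is a non-empty finite set of zeros of $\nu_\psi$.

If $\Lambda$ meets $D$, then $\Lambda$ is a single $G$-orbit and $C_i$ has no exceptional components for large $i$.
\end{lemma}

\begin{proof}
The structures converge to the product complex structure on $Y$. The $\widehat C_i$ are homologous to $|G|$ copies of $\Sigma$, so they have bounded area. By Gromov compactness for subvarieties \cite[\S3]{T98}, a subsequence converges to a holomorphic cycle, both as currents and in the Hausdorff sense.

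The limit has zero $\tau$-area, so it is a $G$-invariant sum of $|G|$ curves $\Sigma\times\{p_j\}$. In the Kummer case either $p_2=-p_1$, or both points are $2$-torsion. Either way, $\nu_\psi$ takes the same value at both, by admissibility.

Let $\vartheta$ be a holomorphic $1$-form on $\Sigma$. The form $\vartheta\wedge\zeta$ has type $(2,0)$, so it vanishes on $\widehat C_i$. The closed form $\vartheta\wedge dz$ integrates to zero over $\widehat C_i$, for homological reasons. By (\ref{zeta}),
\[
\zeta=dz-i\eps_i\big(\theta_{(\psi_i)_x}+i\theta_{(\psi_i)_y}\big)+O(\eps_i^2).
\]
Divide by $\eps_i$ and pass to the limit. Using $\int_\Sigma\vartheta\wedge\theta_{Iv}=-i\int_\Sigma\vartheta\wedge\theta_v$, we get
\[
\sum_j\int_\Sigma\vartheta\wedge\theta_{\nu_\psi(p_j)}=0 .
\]
A real class which pairs trivially with all holomorphic $1$-forms is zero. Hence $\nu_\psi(p_j)=0$.

Finally, $D$ contains no $2$-torsion points. So if $\Lambda$ meets $D$, it is one free orbit, and the other components of $C_i$ eventually miss the exceptional curves. An exceptional curve $E_0$ of multiplicity $m$ in $C_i$ then satisfies $-2m=e\cdot E_0=0$.
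\end{proof}

\subsection{The K\"ahler family}
For $v\in V$, take $\psi=v\,dx$ and $\lambda=0$. Then $\nu_\psi\equiv v$, and $\zeta=dz-i\eps\theta_v$ is closed. So we have a K\"ahler structure on $X$, which we denote $X_v$. The forms $\vartheta\wedge\zeta$ are holomorphic on $X_v$. (In the Kummer case they are $G$-invariant, and extend over the resolution.) They satisfy
\begin{equation}\label{period}
\int_e\vartheta\wedge\zeta=-i\eps\int_\Sigma\vartheta\wedge\theta_v .
\end{equation}

Let $S\subset X$ be the surface $\{w\}\times T$ in the product case, and the proper transform of $(\{w\}\times T)/G$ in the Kummer case, where $w$ is a Weierstrass point. In both cases $e\cdot S=1$. We regard $D$ as a disk in $S$.

\begin{lemma}\label{lem:kahler}
Let $v$ range over a ball about $0$ in $V$, and let $p$ range over the interior of $D$. For large $r$, consider the solutions on $X_v$ in $\mathfrak{s}_\omega+e$, with perturbation $\eta_r^+$, which satisfy $\Phi_1(p)=0$. This parametrised moduli space is transversely cut out, and projects diffeomorphically onto $\{0\}\times\mathrm{int}\,D$. The zero set of $\Phi_1$ is the curve $\Sigma\times\{p\}$.
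\end{lemma}

\begin{proof}
We follow the approach of \cite{Kr}. On a K\"ahler surface the equations, for a connection $A$ on $E$, include
\[
\bar\partial_A\Phi_1+\bar\partial_A^*\Phi_2=0,\qquad F_A^{0,2}=c_0\,\overline{\Phi}_1\Phi_2 ,
\]
with $c_0$ a positive constant. Apply $\bar\partial_A$ to the first equation and pair with $\Phi_2$. This gives
\begin{equation}\label{weitz}
c_0\int|\Phi_1|^2|\Phi_2|^2+\int|\bar\partial_A^*\Phi_2|^2=0 .
\end{equation}
For large $r$ it follows that $\Phi_2=0$. Solutions then correspond to effective divisors $C$ in the class $e$, and the kernel of the gauge-fixed linearisation is $H^0(\mathcal{O}_C(C))$ \cite{FM99}.

By (\ref{period}), such divisors exist only for $v=0$. Since $e^2=0$, they are contained in fibers of $X_0\to T/G$. So the only one through $p$ is $C=\Sigma\times\{p\}$, for which $H^0(\mathcal{O}_C(C))=\C$.

The problem parametrised by $v$, without the constraint, has index $2g+(2-2g)=2$. To see that it is regular at $C$, we show that its kernel has dimension $2$. Extend a kernel element $(\dot v,\dot A,\dot\Phi_1,\dot\Phi_2)$ to a path which solves the equations up to $O(t^2)$. Every $X_v$ is K\"ahler and $\Phi_2=O(t)$, so (\ref{weitz}) holds along the path up to $O(t^3)$. Hence $\dot\Phi_2=0$, and so $F_A^{0,2}=O(t^2)$. The periods (\ref{period}) are then $O(t^2)$, which forces $\dot v=0$. The kernel is thus $H^0(\mathcal{O}_C(C))$.

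Finally, $C$ meets $S$ transversely. So the constraint is transverse, and its zero set near $C$ is a graph over $p$.
\end{proof}

\subsection{Deforming to the K\"ahler family}

\begin{proposition}\label{prop:comparison}
Let $Z$ be a compact oriented manifold of dimension $2g-2$ or, in the Kummer case, a compact spin manifold of dimension $2g-1$. Let $\psi_b$, $b\in Z$, be a smooth family of admissible forms which equal $\psi^0$ outside $G\cdot D$. Suppose that
\[
\nu:Z\times D\to V,\qquad \nu(b,p)=\nu_{\psi_b}(p),
\]
has $0$ as a regular value and has no zeros over $\partial Z$.

For $\eps$ small, and then $r$ large, let $M$ be the moduli space over $Z$ in $\mathfrak{s}_\omega+e$ for a small generic perturbation of $\eta_r^+(\omega^0_{\psi_b},J^0_{\psi_b})$. Then, up to orientation, $M$ is oriented bordant, respectively spin bordant, to $\nu^{-1}(0)$ with its normal bundle framed by $d\nu$.
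\end{proposition}

\begin{proof}
For $(b,p,t)\in Z\times D\times[0,1]$, consider the admissible form
\[
\psi_{b,p,t}=(1-t)\psi_b+t\,\nu(b,p)\,dx
\]
and the almost-K\"ahler structure it defines with $\lambda=0$. At $t=0$ this is the given family, and at $t=1$ it is the K\"ahler surface $X_{\nu(b,p)}$. The value of $\nu_{\psi_{b,p,t}}$ at the point $p$ is $\nu(b,p)$ for all $t$. Fix a point $p_0\in\partial D$.\\

(i) We first locate the zeros of $\Phi_1$. Since $\nu_{\psi^0}\neq0$, the function $\nu_{\psi_b}$ vanishes only in the interior of $G\cdot D$. By Lemma \ref{lem:curves}, subvarieties $C$ in the class $e$ have the following properties when $\eps$ is small.
\begin{itemize}
\item[(a)] For $t=0$, there are none over $\partial Z$, and $C$ is disjoint from $S\setminus\mathrm{int}\,D$.
\item[(b)] If $C$ is holomorphic for the parameter $(b,p,t)$ and $p\in C$, then $b\notin\partial Z$, $p\notin\partial D$ and $p_0\notin C$.
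\end{itemize}
Indeed, take a sequence of counterexamples to (b) with $\eps\to0$. In the limit we have $\Lambda=G\cdot p$ and $\nu(b,p)=0$. So $(b,p)$ is an interior point and $p_0\notin\Lambda$, which is a contradiction. The proof of (a) is the same.

Fix such an $\eps$. By Theorem \ref{thm:taubes}, for large $r$ statements (a) and (b) hold for solutions of the equations, with the zero set of $\Phi_1$ in place of $C$. By compactness of the moduli spaces, they survive small changes of the perturbation.\\

(ii) Consider the moduli space over $Z\times D\times[0,1]$. The value $\Phi_1(p)$ is a section of a complex line bundle $\mathcal{L}$ over it. Let $N$ be its zero set. Over $t=1$ the constrained problem is pulled back from that of Lemma \ref{lem:kahler} by the map
\[
(b,p)\mapsto(\nu(b,p),p),
\]
which is transverse to $\{0\}\times D$. So it is already regular. Away from $t=1$, we make $N$ regular by small generic changes of the perturbation and of the section. At $t=0$ we take the perturbation to depend on $b$ only, so that the unconstrained moduli space there is $M\times D$.

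By (b), $N$ is a compact manifold with boundary $N_0\sqcup N_1$, lying over $t=0$ and $t=1$. Its stable tangent bundle is
\[
T(Z\times D\times[0,1])\oplus\Ind\ominus\mathcal{L}.
\]
Where $\Phi_1(p_0)\neq0$, we trivialise $\mathcal{L}$ by parallel transport of $\Phi_1(p_0)$ along the segment from $p_0$ to $p$. By (b), this trivialisation is defined along $N$, and by (a) it is defined on $M\times D$. Hence $N$ is oriented, and spin in the Kummer case.\\

(iii) In this trivialisation $N_0$ is the zero set of a map $M\times D\to\C$. By (a), the map has no zeros on $M\times\partial D$, and it equals $1$ on $M\times\{p_0\}$. It winds once around each circle $\{m\}\times\partial D$, because $\Phi_1|_S$ is a section of a line bundle of degree $e\cdot S=1$ with no zeros outside $D$.

These facts determine the homotopy class of $M\times\partial D\to\C^*$. So the map is homotopic, without zeros on the boundary, to a complex affine function of $p$ alone. Thus $N_0$ is framed bordant in $M\times D$ to $M\times\{\mathrm{pt}\}$.\\

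(iv) The manifold $N_1$ is $\nu^{-1}(0)$. Its structure is pulled back from an orientation, or spin structure, on the normal bundle of $\{0\}\times\mathrm{int}\,D$ in $V\times\mathrm{int}\,D$. Since the disk is contractible, this is the product structure, up to orientation. So $N_1$ carries the structure induced by $d\nu$. Together with (iii), this proves the proposition.
\end{proof}

\begin{proposition}\label{prop:values}
For small $\eps$ we have $q_e(\mathbf{y})=\pm1$. Moreover, $q'_e(\mathbf{x})=\pm2$ in the product case, and $q'_e(\mathbf{x})=1\in\Z/2$ in the Kummer case.
\end{proposition}

\begin{proof}
Let $\psi$ range over the positive forms $\psi_{c,s}$ with $(c,s)\in\partial W$. We deform the family $\widetilde\omega_\psi$, with its almost-complex structures, inside $\mathcal{N}_e$ in three stages:
\[
\widetilde\omega_\psi\ \rightsquigarrow\ \omega_\psi\ \rightsquigarrow\ \omega_\psi+\mu=\omega_\psi^1\ \rightsquigarrow\ \omega_\psi^0 .
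\]
In the first stage $e$ has area zero, by Lemma \ref{lem:forms}(1). In the second, $J$ does not change. In the third there are no subvarieties in the class $e$ for small $\eps$, by Lemma \ref{lem:curves}, since $\nu_\psi$ is nowhere zero. So the invariants of these families can be computed from Propositions \ref{prop:properties}(2) and \ref{prop:comparison}.

Take first $Z=\{\delta\}\times\{|s|\leq s_0\}$. By Lemma \ref{lem:family}(3), $\nu^{-1}(0)$ is a single point. Hence $q_e(\mathbf{y})=\pm1$.

In the Kummer case, take $Z=W$. Now $\nu^{-1}(0)$ is the circle $\{|c|=\delta\}$. With the product normal framing it would inherit the bounding spin structure. By (\ref{framing}), the framing $d\nu$ differs from the product framing by a generator of $\pi_1SO(2g)$. So the circle inherits the non-bounding structure, and $q'_e(\mathbf{x})=q'_e(\xi)=1$.

In the product case, let $\Gamma$ be a generic family of perturbations defining $q_e(\mathbf{y})$. Then $R_t^*\Gamma$ is a regular family defining $q'_e(\xi)$. Its moduli space is $S^1\times M(\Gamma)$, with the product orientation up to a global sign. The holonomy of $R_t^*\widehat A$ around $\ell$ equals the holonomy of the determinant connection $\widehat A$ around $R_t(\ell)$. These circles sweep out the fiber $F$ once. So on each component the holonomy has degree
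\[
\pm\,c_1(\mathfrak{s}_\omega+e)\cdot F=\pm(2e-K)\cdot F=\pm2 ,
\]
with sign determined by that of the corresponding point of $M(\Gamma)$. Hence $q'_e(\mathbf{x})=q'_e(\xi)=\pm2\,q_e(\mathbf{y})=\pm2$.
\end{proof}

Already, this shows that $\mathbf{x}$ has non-zero image in $\mathcal{H}_{2g-3}(X,\omega)$.

\section{Infinite-generation results}\label{sec:infinite}

Choose a smooth odd function $m:\R\to\R$ with $m(y+1)=m(y)+2$, equal to $0$ near $0$ and to $1$ near $\frac12$. The shear
\[
\sigma(q,x,y)=(q,\,x+m(y),\,y)
\]
preserves $\tau+k\mu$ and commutes with $G$. It is the identity near $y=0$ and $y=\frac12$. So $\varphi=\Theta^{-1}\sigma\Theta$ defines a symplectomorphism of $(X,\omega)$, which fixes $\ell$ pointwise in the product case. For $j\in\Z$, put
\[
e_j=(\varphi^j)^*e,\qquad \mathbf{x}_j=(\varphi^j)^*\mathbf{x},\qquad \mathbf{y}_j=(\varphi^j)^*\mathbf{y}.
\]
We have $e_j^2=0$, $K\cdot e_j=2g-2$ and $[\omega]\cdot e_j=0$. Under $\Theta$, the class $e_j$ corresponds to the graph of a translate of the map $(u_2+2jku_1,\,-ku_1):\Sigma\to T$. Hence the $e_j$ are pairwise distinct.

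\begin{lemma}\label{lem:finite}
There is $N_0\geq1$ such that $q'_{e_j}(\mathbf{x})=0$ and $q_{e_j}(\mathbf{y})=0$ whenever $|j|\geq N_0$.
\end{lemma}

\begin{proof}
Equip the compact fillings of Proposition \ref{prop:sphere}(2) with compatible almost-complex structures. The number $F\cdot e_j$ does not depend on $j$. So, on these fillings, the area of $e_j$ is bounded independently of $j$.

The integral of a fixed closed $2$-form over a subvariety is bounded by a constant times its area. Hence only finitely many of the $e_j$ are represented by a subvariety anywhere in the fillings. For the other values of $j$ the fillings lie in $\mathcal{N}_{e_j}$, and Proposition \ref{prop:properties}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:product} and \ref{thm:elliptic}]
By Proposition \ref{prop:properties}(3) and (\ref{coker}), each $q'_{e_i}$ is a homomorphism on $\mathcal{H}_{2g-3}(X,\omega)$. By Proposition \ref{prop:properties}(4),
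\[
q'_{e_i}(\mathbf{x}_j)=\pm\,q'_{e_{i-j}}(\mathbf{x}).
\]
Restrict $i$ and $j$ to multiples of $N_0$. By Lemma \ref{lem:finite} and Proposition \ref{prop:values}, the matrix $q'_{e_i}(\mathbf{x}_j)$ is then diagonal with non-zero diagonal entries.

In the product case these entries are integers, so the images of the $\mathbf{x}_j$ are linearly independent in $\mathcal{H}_{2g-3}(X,\omega)$. By Moser's theorem, any product form with area ratio $k$ is symplectomorphic to a multiple of $\omega$. This proves Theorem \ref{thm:product}.

In the Kummer case, the homomorphism
\[
(q'_{e_i})_{i\in N_0\Z}:\mathcal{H}_{2g-3}(X,\omega)\to\prod_{i}\Z/2
\]
has infinite-dimensional image. Take $g=n-1$ and rescale $\omega$ to make its class integral. This proves Theorem \ref{thm:elliptic}.

In both cases $\pi_{2g-3}\Ham(X,\omega)$ is an abelian group with a subgroup which is not finitely generated. So it is not finitely generated either.
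\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mcg}]
Take $g=2$ in the Kummer case. By (\ref{LES}) and Proposition \ref{prop:properties}(3), each $q_{e_i}$ descends to a homomorphism $\pi_0\Symp_0(X,\omega)\to\Z$. As above, for $i,j\in N_0\Z$ the matrix $q_{e_i}(\mathbf{y}_j)$ is diagonal with entries $\pm1$.
\end{proof}

\end{document}
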